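\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Thomas--Yau conjecture fails\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every complex dimension $n\ge 3$ we construct a compact Calabi--Yau manifold containing embedded Lagrangians of arbitrarily small phase which satisfy the hypotheses of the Thomas--Yau conjecture, but whose homology class contains no special Lagrangian, embedded or immersed. They arise by closing up a Lagrangian cobordism between surfaces in a K3 surface. A variant gives counterexamples with vanishing Floer obstruction classes in a simply connected fourfold.
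\end{abstract}

\tableofcontents

\section{Introduction}

Let $(Y,\omega,\Omega)$ be a compact Calabi--Yau manifold of complex dimension $n$. An oriented Lagrangian $L$ has a phase function $\theta$ and a period $Z(L)$, defined by
\[
\Omega|_L=e^{i\theta}\vol_L,\qquad Z(L)=\int_L\Omega .
\]
It is \emph{special} if $e^{i\theta}$ is constant, and we call it \emph{$\eps$-special} if $|\theta|<\eps$ everywhere. Thomas and Yau conjectured that a suitably stable Lagrangian can be deformed to a special one. We show:

\begin{theorem}\label{thm.main}
For every $n\ge3$ there are a compact Calabi--Yau $n$-fold $Y$, a class $\alpha\in H_n(Y;\ZZ)$ and a number $c>0$ with the following properties.
\begin{enumerate}
\item[(a)] All periods of $\Omega$ lie in $\ZZ+ic\ZZ$, and $Z(\alpha)=1$.
\item[(b)] For every $\eps>0$, the class $\alpha$ is represented by a connected, embedded, $\eps$-special Lagrangian.
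\item[(c)] No immersed special Lagrangian represents $\alpha$.
\end{enumerate}
\end{theorem}

Part (a) makes the Lagrangians of (b) stable, and (c) leaves them nothing to be deformed to. To make this precise, let us recall the conjecture.

A Lagrangian is \emph{graded} if a real-valued lift of $\theta$ has been chosen. It is \emph{almost calibrated} if this lift satisfies $|\theta|<\pi/2$. Thomas and Yau assign to a graded Lagrangian with $Z(L)\neq0$ a phase $\phi(L)\in\RR$, which is an argument of $Z(L)$. They test $L$ against all graded connect sums $L_1\#L_2$ Hamiltonian isotopic to it, using one of two conditions:
\begin{enumerate}
\item[(TY1)] the interval between $\phi(L_1)$ and $\phi(L_2)$ is never contained in the interval $(\inf_L\theta,\sup_L\theta)$;
\item[(TY2)] one always has $\vol(L)\le |Z(L_1)|+|Z(L_2)|$.
\end{enumerate}
Both are stated in~\cite{TY} in terms of the phases $\phi(L_i)$, so it is understood that $Z(L_i)\ne0$. Conjecture~7.3 of~\cite{TY} asserts that, under either condition, the mean curvature flow of $L$ exists for all time and converges to a special Lagrangian Hamiltonian isotopic to $L$. It refines the conjecture of Thomas~\cite{Th} that such a special Lagrangian exists exactly when there is no decomposition with $\phi(L_1)\ge\phi(L_2)$. All we shall need to know about graded connect sums\footnote{In particular it does not matter whether the sum is taken at points or along clean intersections.} is that $[L_1\#L_2]=[L_1]+[L_2]$.

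Versions of the conjecture have been proved in the presence of symmetry, by Thomas and Yau in Milnor fibres and by Lotay and Oliveira in Gibbons--Hawking spaces~\cite{LO}. On the negative side, Wolfson~\cite{Wo} found a Lagrangian sphere in a K3 surface whose class contains no special Lagrangian, with no claim of stability. Neves~\cite{Ne} produced finite time singularities in every Hamiltonian isotopy class in a Calabi--Yau surface, from initial data whose phase has large oscillation. Joyce~\cite{Jo15} argued that the conjecture is unlikely to hold as stated. He proposed a replacement allowing surgeries and singular limits, and Li~\cite{Li} has developed one in terms of currents. We know of no earlier example which satisfies (TY1) or (TY2) and violates the conclusion.

Our use of cobordisms resembles that of Tanaka~\cite{Ta}. In that work, isotopies are traded for their Lagrangian suspensions. A cobordism in $X\times T^*\RR$ is then made into a brane in its own right, one dimension higher, by bending its two ends, and Floer theory is shown to see this brane as the kernel of the cobordism. We also make a brane out of a cobordism, but we glue its two ends to each other by an automorphism $g$ of $X$. An almost special Lagrangian can then be any slowly varying cobordism from an almost special surface to its image under $g$. A special Lagrangian in the same class is forced to be constant, and so to come from a $g$-invariant holomorphic curve. We arrange that all the relevant invariant curves have cusps.

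One might hope to rescue the conjecture by assuming that $Y$ is simply connected, or that the obstruction classes of Floer theory vanish. This does not help.

\begin{theorem}\label{thm.four}
There are a simply connected compact Calabi--Yau fourfold $Y'$ and a class $\alpha'$ satisfying (a) and (b), with the following further properties. The Lagrangians $L$ in (b) are diffeomorphic to
\[
(S^2\times S^2)\,\#\,(S^1\times S^3)\,\#\,(S^1\times S^3),
\]
and $H^*(Y';\QQ)\to H^*(L;\QQ)$ is onto in even degrees. Every immersed special Lagrangian representing $\alpha'$ is diffeomorphic to $T^2\times S^2$.
\end{theorem}

\subsection{Applications}

We begin with stability, which is a matter of arithmetic.

\begin{cor}\label{cor.stable}
For small $\eps$, the Lagrangians of Theorems~\ref{thm.main} and~\ref{thm.four} satisfy both (TY1) and (TY2). Their class is not a sum of two classes of non-empty almost calibrated Lagrangians.
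\end{cor}

\begin{proof}
Suppose $[L]=[L_1]+[L_2]$, and that $Z_i=Z(L_i)$ are non-zero. The numbers $\re Z_i$ are integers with sum $1$, so they are not both positive. This gives (TY1) and the last claim.

If the $Z_i$ are real, then $|Z_1|+|Z_2|\ge3$. Otherwise
\[
|Z_1|+|Z_2|\ \ge\ |Z_1+\overline{Z_2}|\ =\ |1+2i\im Z_1|\ \ge\ \sqrt{1+4c^2}.
\]
On the other hand $1=\int_L\cos\theta$, so $\vol(L)\le1/\cos\eps$. This gives (TY2).
\end{proof}

Mean curvature flow and Hamiltonian isotopy preserve both the homology class and the diffeomorphism type. Hence:

\begin{cor}
Conjecture~7.3 of~\cite{TY} is false in every complex dimension $n\ge3$, under either of its hypotheses. So is the conjecture of Thomas, in the form where $L$, $L_1$ and $L_2$ are almost calibrated.
\end{cor}

For a relatively spin Lagrangian, the obstructions to defining Floer cohomology after a bulk deformation lie in the cokernel of $H^{\mathrm{even}}(Y;\QQ)\to H^{\mathrm{even}}(L;\QQ)$, by~\cite[Theorem C]{FOOO}. The Lagrangians of Theorem~\ref{thm.four} are spin, and therefore:

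\begin{cor}
In dimension four, both conjectures fail for Lagrangians all of whose obstruction classes vanish.
\end{cor}

Finally, an immersed representative of $\alpha$ with volume $1$ would be calibrated by $\re\Omega$, hence special~\cite{HL}. This gives a statement about the variational approach.

\begin{cor}
In Theorem~\ref{thm.main}, the infimum of the volume of embedded Lagrangians in the class $\alpha$ equals the calibrated bound $|Z(\alpha)|$. No immersed submanifold attains it.
\end{cor}

\begin{remark}
Here is what we do not prove. Our manifolds have reducible holonomy, which the argument uses, and we say nothing about holonomy $SU(n)$ or about $n=2$. We do not decide whether the flow degenerates in finite or in infinite time. We do not check the stability of Thomas against summands $L_i$ that are not almost calibrated; no such restriction is needed for (TY1) and (TY2). The reformulations in~\cite{Jo15,Li} are not contradicted, since $\alpha$ is represented by a special Lagrangian with a locus of cusps.
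\end{remark}

\subsection{Outline of the proof}

We start from an elliptic K3 surface $X$ with icosahedral symmetry, and an automorphism $g$ of order five. Only two fibres are preserved by $g$, and both are cuspidal. After hyperk\"ahler rotation, the fibres are special Lagrangian. For $n=3$, the manifold $Y$ is the mapping torus of $g$ times a circle, and $\alpha$ is the class of the mapping torus of a cuspidal fibre. The icosahedral symmetry controls the periods (Lemma~\ref{lem.periods}).

Next we unfold the cusp into a node. No unfolding in our family is $g$-invariant, but there is a path from one of them to its image under $g$. The suspension of this path is a cobordism, which closes up to an immersed Lagrangian of small phase (Lemma~\ref{lem.brane}).

We remove its double points by surgery, that is, by forming geometric mapping cones. This can be done while keeping the phase small, provided that each double point has index $1$ or $n-1$ (Lemma~\ref{lem.neck}). In dimension three the proviso comes almost for free.

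Lastly, $Y$ carries a second calibration which takes the value $1$ on $\alpha$. It forces a special Lagrangian in this class to come from a $g$-invariant fibre (Lemma~\ref{lem.none}).

\begin{remark}
The individual tools are not new. Lagrangian surgery is due to Lalonde--Sikorav and Polterovich~\cite{Po}, and Chekanov used it to make immersed cobordisms embedded~\cite{Ch}. Resolving double points of special Lagrangians by Lawlor necks goes back to Butscher, Lee and Joyce~\cite{Bu,Le,Jo03}; see also~\cite{KS} for surgeries on almost calibrated Lagrangians. Excluding special Lagrangians by showing that they would be holomorphic is an idea used in~\cite{Wo}. No Floer theory enters the proofs of the two theorems.
\end{remark}

\subsection{Some conventions}

A Calabi--Yau manifold is a K\"ahler manifold with a parallel holomorphic volume form $\Omega$, normalized so that $|\Omega|$ restricts to the volume density on Lagrangian planes. In particular it is Ricci-flat. Lagrangians are closed unless they lie in $\CC^n$. We write $z=q+ip$ for the coordinate on $\CC=T^*\RR$. The distance between two planes is their largest principal angle. We always assume $\eps\le\pi/4$.

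\section{Recollections}

\subsection{Phases and indices}\label{sec.index}

An unoriented Lagrangian plane $P$ has a phase $\arg\Omega|_P\in\RR/\pi\ZZ$. If all tangent planes of $L$ have phase in $(-\eps,\eps)$ modulo $\pi$, then $\re\Omega$ orients $L$ and makes it $\eps$-special. So we need not track orientations separately.

Let $P_-,P_+$ be transverse Lagrangian planes with phases $\theta_\pm\in(-\eps,\eps)$. In a suitable unitary frame,
\begin{equation}\label{eq.planes}
P_-=\RR^n,\qquad P_+=e^{i\phi_1}\RR\oplus\dots\oplus e^{i\phi_n}\RR,\qquad \phi_j\in(0,\pi).
\end{equation}
The \emph{index} of the pair is the integer $\mu\in\{0,\dots,n\}$ defined by
\begin{equation}\label{eq.index}
\phi_1+\dots+\phi_n=\mu\pi+\theta_+-\theta_- .
\end{equation}
Three facts follow directly. Exchanging the planes replaces $\phi_j$ by $\pi-\phi_j$ and $\mu$ by $n-\mu$. The index is additive under products. If $\mu$ is $0$ or $n$, then the two planes are at distance less than $2\eps$.

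\subsection{Lawlor necks}\label{sec.lawlor}

Suppose that $n\ge3$ and that the angles in~(\ref{eq.planes}) have sum $\pi$. Then $\CC^n$ contains a properly embedded special Lagrangian $S^{n-1}\times\RR$ asymptotic to $P_-\cup P_+$; see~\cite{La,Jo03}. Its two ends are graphs, over the complements of balls in $P_\pm$, of one-forms $dk_\pm$ with $|\nabla^jk_\pm|=O(r^{2-n-j})$.

\subsection{Suspensions}\label{sec.suspension}

Let $\iota^q:S\to(X,\omega_X)$, $q\in\RR$, be a smooth family of Lagrangian immersions of a sphere, and put $V=\partial_q\iota^q$. The one-form $\omega_X(V,d\iota^q(\cdot))$ on $S$ is closed, so it equals $dH^q$ for a unique function $H^q$ vanishing at a chosen base point. The \emph{suspension}
\begin{equation}\label{eq.suspension}
\Psi:S\times\RR\to X\times\CC,\qquad \Psi(u,q)=\big(\iota^q(u),\,q-iH^q(u)\big)
\end{equation}
is a Lagrangian immersion for $\omega_X+dq\wedge dp$. Over an interval of values of $q$, it is an immersed cobordism between the first and last members of the family.

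\subsection{Hyperk\"ahler rotation}\label{sec.rotation}

Let $(X,J)$ be a K3 surface with a K\"ahler class $h$. By Yau's theorem~\cite{Ya}, $h$ contains a unique Ricci-flat K\"ahler form $\omega_1$. Let $\omega_2+i\omega_3$ be a holomorphic two-form, scaled so that $\omega_1^2=\omega_2^2=\omega_3^2$; we remain free to multiply it by a unit complex number. For another complex structure compatible with the same metric,
\[
\omega_X=\omega_3,\qquad \Omega_X=\omega_1+i\omega_2
\]
is a Calabi--Yau structure. Every $J$-holomorphic curve is special Lagrangian of phase $0$ for it. An automorphism of $(X,J)$ fixing $h$ and the holomorphic two-form preserves all of this.

Below, the words \emph{curve}, \emph{complex line} and \emph{holomorphic} always refer to $J$.

\section{The K3 surface, algebraically: the periods}

In this section we define the manifolds and classes of the two theorems, and prove (a).

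Let $X\to\PP^1$ be the Weierstrass elliptic surface
\begin{equation}\label{eq.K3}
y^2=x^3+f(t_0,t_1),\qquad f=t_0t_1\,(t_0^{10}+11t_0^5t_1^5-t_1^{10}),
\end{equation}
where $t_0,t_1,x,y$ have weights $1,1,4,6$. The form $f$ has twelve simple zeros. So $X$ is a smooth K3 surface, all fibres are irreducible, and the singular fibres are twelve cuspidal cubics. Write $F$ for the fibre class and $\sigma$ for the section at infinity. Then $F^2=0$, $F\cdot\sigma=1$ and $\sigma^2=-2$.

The form $f$ is Klein's invariant of the binary icosahedral group~\cite{Kl}. This group acts on $X$ through the variables $t_0,t_1$, and its centre acts trivially. We obtain a faithful action of $A_5$ which preserves $F$ and $\sigma$. It fixes the holomorphic two-form because $A_5$ is perfect. In the affine chart $t=t_0/t_1$, one of its elements is
\[
g(t,x,y)=(\zeta t,\zeta^2x,\zeta^3y),\qquad \zeta=e^{2\pi i/5}.
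\]
The only $g$-invariant fibres lie over $t=0$ and $t=\infty$. Both are cuspidal.

\begin{lemma}\label{lem.K3}
There are an even integer $d>0$ and two $g$-invariant structures as in Section~\ref{sec.rotation} on this surface, denoted $X$ and $X'$, with integral K\"ahler classes $h$ and $h'$, such that:
\begin{enumerate}
\item $h\cdot F=1$, and the periods of $\Omega_X$ lie in the ring $R=\ZZ+i\sqrt d\,\ZZ$;
\item $h'\cdot\sigma=1$, and the periods of $\Omega_{X'}$ lie in $\ZZ+ic\ZZ$, where $c=2/\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We count invariant classes as in~\cite{Mu}. A symplectic automorphism of order $2$, $3$ or $5$ has $8$, $6$ or $4$ fixed points respectively~\cite{Ni}. By the Lefschetz formula,
\[
\dim H^*(X;\QQ)^{A_5}=\tfrac1{60}\,(24+15\cdot8+20\cdot6+24\cdot4)=6 .
\]
So the invariant part of $H^2(X;\QQ)$ has dimension $4$, and the orthogonal complement of $F$ and $\sigma$ in it is a rational plane. The real and imaginary parts of the holomorphic two-form span this plane over $\RR$. After multiplying by a unit complex number, we may assume that $[\omega_2]$ is a positive multiple of an integral class $k$. Put $d=k^2$, which is even and positive.

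For $m\ge3$ the class $\sigma+mF$ is ample by Nakai's criterion. Indeed its square is $2m-2$, and its degree is $1$ on fibres, $m-2$ on $\sigma$, and at least $m$ on all other irreducible curves. For this K\"ahler class, the normalization $\omega_2^2=\omega_1^2$ gives
\[
[\omega_2]=\sqrt{(2m-2)/d}\;k .
\]
Take $m=1+d^2/2$ for $X$, and $m=3$ for $X'$.
\end{proof}

Now define
\[
Y_3=(X\times\CC)\big/\big\langle\,(\xi,z)\mapsto(g\xi,z+1),\ \ (\xi,z)\mapsto(\xi,z+i\sqrt d)\,\big\rangle,
\]
with $\omega=\omega_X+dq\wedge dp$ and $\Omega=\Omega_X\wedge dz$. The action is free and cocompact and preserves the Calabi--Yau structure. As a smooth manifold, $Y_3$ is the product of a circle with the mapping torus $X_g$ of $g$. For $n\ge3$ put $Y_n=Y_3\times(\CC/R)^{n-3}$, and write $z_j=q_j+ip_j$, $1\le j\le n-2$, for the flat coordinates, with $z_1=z$.

Let $F_0$ be the fibre over $t=0$. We let $\alpha\in H_n(Y_n;\ZZ)$ be the class of
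\[
(F_0\times\RR)/\ZZ\ \times\ (\RR/\ZZ)^{n-3}\ \subset\ \{p_1=\dots=p_{n-2}=0\}.
\]
Finally, put $Y'=X\times X'$ with the product Calabi--Yau structure, and $\alpha'=F\times\sigma$.

\begin{lemma}\label{lem.periods}
Both $(Y_n,\alpha)$ and $(Y',\alpha')$ satisfy (a), with $c=2/\sqrt d$.
\end{lemma}

\begin{proof}
We have $Z(\alpha)=h\cdot F=1$ and $Z(\alpha')=(h\cdot F)(h'\cdot\sigma)=1$. Since $d$ is even, $\ZZ+ic\ZZ$ is an $R$-submodule of $\CC$ containing $R$. The claim for $Y'$ now follows from the K\"unneth formula.

Since $H_1(X)=0$, the Wang sequence shows that $H_2(X)\to H_2(X_g)$ is onto. Hence $\Omega_X$, regarded as a closed form on $Y_n$, has periods in $R$. So does each $dz_j$. These classes therefore come from cohomology with coefficients in the ring $R$, and so does their product $[\Omega]$.
\end{proof}

\section{The cobordism, geometrically: an immersed brane}

Our aim here is the following.

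\begin{lemma}\label{lem.brane}
For every $\eps>0$, the class $\alpha\in H_3(Y_3)$ is represented by an $\eps$-special immersion of $S^2\times S^1$ whose only self-intersections are transverse double points of index $1$ or $2$.
\end{lemma}

We first build the slices of the cobordism. As $f$ has a simple zero at $t=0$, the functions $(x,y)$ are holomorphic coordinates on a $g$-invariant ball in $X$ around the cusp of $F_0$. Let $S=\CC\cup\{\infty\}$, and let $\iota_0:S\to F_0$ be the normalization $u\mapsto(u^2,u^3)$. It is injective, and an immersion away from $u=0$. Throughout this section, $C$ and the constants implicit in $O(\cdot)$ are independent of the small parameters $a$ and $\delta$.

\begin{lemma}\label{lem.slices}
The map $\iota_0$ extends to a smooth family of maps $\iota_a:S\to X$, defined for small $a\in\CC$, with $g\,\iota_a(u)=\iota_{\zeta^2a}(\zeta u)$. For $a\ne0$:
\begin{enumerate}
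\item $\iota_a$ is a Lagrangian immersion with phase $O(|a|)$;
\item its only self-intersection is the double point $u=\pm\sqrt a$;
\item the two tangent planes there are complex lines, at distance at least $|a|^{1/2}/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u$ in a fixed small disc, put
\[
j_a(u)=(u^2,\ u^3-au).
\]
This family is holomorphic, hence Lagrangian of phase $0$, and has the stated equivariance. For $a\neq0$, the map $j_a$ is an immersion whose only double point is $u=\pm\sqrt a$. The tangent lines there are spanned by $(1,\pm\sqrt a)$.

We glue $j_a$ to $\iota_0$ along a fixed annulus $A=\{r\le|u|\le3r\}$ in the disc. Choose a $g$-equivariant Weinstein chart around $\iota_0(A)$, inside the coordinate ball. For small $a$ and for $u$ near $A$, we can write
\[
j_a(u)=\beta_a(\rho_a(u)),
\]
where $\beta_a$ is a closed one-form and $\rho_a$ is close to the identity. Both depend smoothly on $a$, with $\beta_0=0$ and $\rho_0=\mathrm{id}$.

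The form $\beta_a$ is exact. Indeed, its period is the symplectic area of a cylinder joining the circle $|u|=2r$ in the zero section to its lift to the graph of $\beta_a$. The two boundary circles bound Lagrangian discs, in the images of $j_0$ and $j_a$. These complete the cylinder to a sphere in the coordinate ball, whose area is zero.

Write $\beta_a=dk_a$, where $k_a$ has mean zero on $|u|=2r$. Let $\chi$ be a function of $|u|$ which equals $1$ near $|u|\le r$ and $0$ near $|u|\ge3r$. Define $\iota_a$ to be $j_a$ for $|u|\le r$, to be $\iota_0$ for $|u|\ge3r$, and
\[
\iota_a(u)=d(\chi k_a)\big(u+\chi(u)(\rho_a(u)-u)\big)\qquad\text{for } u\in A .
\]
This family is smooth and equivariant, and consists of Lagrangian immersions for $a\ne0$. The phase vanishes outside $A$. On $A$ it is a smooth function of $(a,u)$ vanishing at $a=0$. This proves (1).

As $a\to0$ we have $\iota_a\to\iota_0$ in $C^1$, so both preimages of any self-intersection tend to $u=0$. There $\iota_a=j_a$, and (2) and (3) follow.
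\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.brane}]
For small $\delta>0$ put
\[
a(q)=\delta e^{4\pi iq/5},\qquad \iota^q=\iota_{a(q)},
\]
so that $\iota^{q+1}(\zeta u)=g\,\iota^q(u)$. Let $\Psi$ be the suspension~(\ref{eq.suspension}), with base point $u=\infty$. Then $H^{q+1}(\zeta u)=H^q(u)$. So $\Psi$ descends to a Lagrangian immersion
\[
\Psi:\ (S\times\RR)\big/\big((u,q)\sim(\zeta u,q+1)\big)\ \longrightarrow\ Y_3,
\]
whose domain is diffeomorphic to $S^2\times S^1$. As $\delta\to0$, it converges to the map $(u,q)\mapsto(\iota_0(u),q)$. Hence it represents $\alpha$.

Next we estimate its tangent planes. The family $\iota_a(u)$ is smooth in $(a,u)$, including at $a=0$, and the first two derivatives of $a(q)$ are $O(\delta)$. Hence $|V|$ and $|\partial_qH^q|$ are $O(\delta)$. Let $e_1,e_2$ be an orthonormal basis of $T_uS$ for the metric induced by $\iota^q$.\footnote{This metric degenerates as $\delta\to0$. Using it is what makes the estimate uniform near the cusp.} Then
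\[
|dH^q(e_j)|=|\omega_X(V,d\iota^q(e_j))|\le|V|=O(\delta).
\]
The tangent plane of $\Psi$ is spanned by the vectors
\[
\big(d\iota^q(e_j),\,-i\,dH^q(e_j)\big),\quad j=1,2,\qquad\text{and}\qquad\big(V,\,1-i\,\partial_qH^q\big).
\]
It therefore lies at distance $O(\delta)$ from $d\iota^q(T_uS)\oplus\RR\partial_q$.

By Lemma~\ref{lem.slices}(1), the phase of $\Psi$ is then smaller than $C\delta$ in absolute value, and $\re\Omega$ induces the standard orientation of its domain. Two points with the same image lie in the same slice. So by Lemma~\ref{lem.slices}(2) and (3), after enlarging $C$, the two tangent planes at any self-intersection are at distance greater than $\sqrt\delta/C$. Fix $\delta$ so small that
\[
C\delta<\eps\qquad\text{and}\qquad 2C\delta<\sqrt\delta/C .
\]

Finally, replace $\Psi$ by the graph of the differential of a generic small function, in a Weinstein neighbourhood of the immersion. The self-intersections become transverse double points. Both strict bounds persist, since the new self-intersections lie close to old ones. By the last fact in Section~\ref{sec.index}, applied with $C\delta$ in place of $\eps$, no double point has index $0$ or $3$.
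\end{proof}

\section{The cones, geometrically: removing double points}

We now show that surgery costs arbitrarily little phase.

\begin{lemma}\label{lem.neck}
Let $N$ be an $\eps$-special immersed Lagrangian in a Calabi--Yau manifold of dimension $n\ge3$, with a transverse double point of index $1$ or $n-1$. Inside an arbitrarily small ball, the two sheets of $N$ can be replaced by an embedded neck $S^{n-1}\times[0,1]$ so that the result is again $\eps$-special. The homology class does not change.
\end{lemma}

\begin{proof}
Order the tangent planes $P_\pm$ so that the index is $1$, and choose a frame as in~(\ref{eq.planes}). Give $\CC^n$ the constant structure of the tangent space at the double point. Fix $\eta>0$. We first construct an embedded Lagrangian $K\cong S^{n-1}\times\RR$ in $\CC^n$ which equals $P_-\cup P_+$ outside a compact set, and whose phase is everywhere within $\eta$ of the interval between $\theta_-$ and $\theta_+$.

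\emph{Step 1: equalizing the phases.} Let $\Sigma=\sum_j\phi_j$, which is $\pi+\theta_+-\theta_-$ by~(\ref{eq.index}). For $\lambda\in[0,1]$ put
\[
\phi_j^\lambda=(1-\lambda)\phi_j+\lambda\,\pi\phi_j/\Sigma\ \in\ (0,\pi).
\]
In coordinates $v+iw$ on $\CC^n$, the plane with these angles is
\[
P^\lambda=\{v_j=\cot(\phi_j^\lambda)\,w_j\},
\]
and its phase is $(1-\lambda)\theta_++\lambda\theta_-$. We have $P^0=P_+$, and the angles of $P^1$ have sum $\pi$.

Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $T$ define
\[
\lambda(w)=\chi\big(T^{-1}\log|w|\big),\qquad
G(w)=\tfrac12\sum_j\cot\big(\phi_j^{\lambda(w)}\big)\,w_j^2 .
\]
The Lagrangian $\Gamma=\{v=\nabla G(w)\}$ equals $P^1$ for $|w|\le1$, and equals $P_+$ for $|w|\ge e^T$. Being a graph over the $w$-plane, it meets $P_-=\{w=0\}$ only at the origin. Since $|\nabla^j\lambda|=O(T^{-1}|w|^{-j})$ for $j=1,2$, the Hessian of $G$ differs from the diagonal matrix $(\cot\phi_j^{\lambda(w)})$ by $O(1/T)$. So for large $T$, the phase of $\Gamma$ is within $\eta$ of the interval between $\theta_-$ and $\theta_+$.

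\emph{Step 2: inserting the neck.} Take the Lawlor neck of Section~\ref{sec.lawlor} for the pair $(P_-,P^1)$. Its phase is $\theta_-$. Cut off the functions $k_\pm$ between the radii $r_0$ and $2r_0$. For large $r_0$ the result is still embedded, it equals $P_-\cup P^1$ outside a compact set, and its phase has changed by $O(r_0^{-n})<\eta$. Scale it down until this compact set lies in the open unit ball, and use it there to replace $P_-\cup\Gamma$. This gives $K$.

\emph{Step 3: transplanting.} Choose a Darboux chart around the double point in which $N$ is $P_-\cup P_+$, and whose differential at the origin is our frame. Replace $P_-\cup P_+$ by the dilate $\rho K$, for small $\rho>0$. On the region that changes, $\Omega$ differs from its value at the origin by $O(\rho)$, and hence so does the phase. As $|\theta_\pm|<\eps$, the result is $\eps$-special when $\eta$ and $\rho$ are small. It agrees with $N$ as an oriented cycle outside a ball, so it has the same class.
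\end{proof}

\section{The second calibration: the special Lagrangians}

It remains to determine the special Lagrangians in our two classes. A special Lagrangian with period $1$ has phase $0$ and volume $1$. We do not assume that it is connected.

\begin{lemma}\label{lem.none}
No special Lagrangian immersion $\nu:N\to Y_n$ represents $\alpha$.
\end{lemma}

\begin{proof}
Consider the closed form
\[
\gamma=\omega_1\wedge dq_1\wedge\dots\wedge dq_{n-2}.
\]
Any oriented $n$-plane has an oriented orthonormal basis $e_1,\dots,e_n$ in which $e_1$ and $e_2$ are killed by every $dq_j$. On this basis, $\gamma$ takes the value
\[
\omega_1(e_1,e_2)\cdot\det\big(dq_j(e_{l+2})\big)_{j,l}.
\]
By the inequalities of Wirtinger and Hadamard, this is at most $1$. Equality holds only for the sum of a complex line in $TX$ and the span of the $\partial_{q_j}$, with the product orientation.

Suppose that $\nu$ exists. Then $\int_N\nu^*\gamma=h\cdot F=1=\vol(N)$, so every tangent plane of $N$ has this form. In particular $N$ fibres over $(\RR/\ZZ)^{n-2}$ by the coordinates $q_j$. The fibre $N_0$ over the origin is a compact Riemann surface, which is holomorphically immersed in $X$. Moreover $\partial_{q_1}$ lifts to a vector field on $N$. Its time-one flow preserves $N_0$ and covers $g^{-1}$, so the image of $N_0$ in $X$ is $g$-invariant.

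If $\beta$ is a closed $g$-invariant two-form on $X$, then
\[
\int_{N_0}\beta=\int_N\beta\wedge dq_1\wedge\dots\wedge dq_{n-2}=\int_{F_0}\beta .
\]
Applying this to $\omega_1$, and to the pullback of an invariant area form on $\PP^1$, gives
\[
[N_0]\cdot h=1,\qquad [N_0]\cdot F=0 .
\]
Since $h$ is integral and ample, the first equation says that $N_0$ is connected and maps with degree one onto an irreducible curve. The second says that this curve is a fibre. Being $g$-invariant, the fibre is cuspidal. Thus $N_0\to X$ is the normalization of a cuspidal cubic, which is not an immersion. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem.product}
If a special Lagrangian immersion $\nu:N\to Y'$ represents $\alpha'$, then $N$ is diffeomorphic to $T^2\times S^2$.
\end{lemma}

\begin{proof}
Let $\omega_1'$ be the form $\omega_1$ of the second factor. The forms $\omega_1^2$ and $(\omega_1')^2$ vanish on the class $F\times\sigma$. Hence
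\[
\int_N\tfrac12(\omega_1+\omega_1')^2=(h\cdot F)(h'\cdot\sigma)=1=\vol(N).
\]
By Wirtinger's inequality, $\nu$ is a holomorphic immersion of a complex surface.

The forms $\nu^*\omega_1^2$ and $\nu^*(\omega_1')^2$ are then non-negative with integral zero, so they vanish. Thus both projections of $N$ have complex rank at most one, and each component of $N$ maps onto a product $D\times D'$ of irreducible curves. The volume of such a component is a positive integer multiple of $(h\cdot D)(h'\cdot D')$. So $N$ is connected, $\nu$ has degree one onto $D\times D'$, and $h\cdot D=h'\cdot D'=1$.

From $[D]\otimes[D']=F\otimes\sigma$ we now get $[D]=F$ and $[D']=\sigma$. So $D$ is a fibre, and $D'=\sigma$ because $\sigma^2<0$. The map $\nu$ is finite of degree one, so it is the normalization of $D\times\sigma$. As it is an immersion, $D$ is not cuspidal. Hence $D$ is a smooth elliptic curve and $N\cong D\times\sigma$.
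\end{proof}

\section{Proof of Theorems~\ref{thm.main} and~\ref{thm.four}}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Take $Y=Y_n$. Part (a) is Lemma~\ref{lem.periods}, and part (c) is Lemma~\ref{lem.none}.

For (b), start with the immersion of Lemma~\ref{lem.brane}. It has finitely many double points, each of index $1$ or $3-1$. Applying Lemma~\ref{lem.neck} to each of them gives a connected, embedded, $\eps$-special Lagrangian $L\subset Y_3$ in the class $\alpha$. For $n>3$, use $L\times(\RR/\ZZ)^{n-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.four}]
Part (a) is Lemma~\ref{lem.periods}, and the last assertion is Lemma~\ref{lem.product}. To construct $L$, we suspend over the sphere $\sigma$ in place of a circle.

Fix $a\neq0$ so small that the immersion $\iota_a$ of Lemma~\ref{lem.slices} is $\eps$-special. The product of $\iota_a$ with the inclusion of $\sigma$ is an $\eps$-special immersion
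\[
S\times\sigma\to X\times X'
\]
in the class $\alpha'$. Its self-intersection locus is $\{\pm\sqrt a\}\times\sigma$.

Let $b$ be a Morse function on $\sigma$ with exactly two critical points. Let $\chi$ be a function on $S$ which equals $1$ near $\sqrt a$ and $0$ near $-\sqrt a$. In a product of Weinstein neighbourhoods, replace the immersion by the graph of $\eta\,d(\chi b)$, for small $\eta>0$. It remains $\eps$-special, and its self-intersections lie near the old ones. There, the two sheets are
\[
D_-\times\sigma\qquad\text{and}\qquad D_+\times\mathrm{graph}(\eta\,db),
\]
where $D_\pm$ are the two branches of $\iota_a$ at its double point. So there are exactly two double points, one over each critical point of $b$, and they are transverse.

We compute their indices. The branches $D_\pm$ both have phase $0$, so by~(\ref{eq.index}) their two angles add up to a multiple of $\pi$. This multiple must be $\pi$, so they contribute $1$. In the second factor, the Hessian of $b$ is definite. The two angles are therefore both close to $0$ or both close to $\pi$, and they contribute $0$ or $2$. The indices are thus $1$ or $3=4-1$.

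Lemma~\ref{lem.neck} now produces an embedded $\eps$-special Lagrangian $L$ in the class $\alpha'$. It is orientable and is obtained from $S^2\times S^2$ by attaching two necks, so it has the stated diffeomorphism type. The group $H_2(L;\QQ)$ is generated by the two sphere factors. Their images $F\times\mathrm{pt}$ and $\mathrm{pt}\times\sigma$ are independent in $H_2(Y';\QQ)$, and $[L]=\alpha'$ is non-zero. So $H_*(L;\QQ)\to H_*(Y';\QQ)$ is injective in even degrees, which is dual to the required surjectivity.
\end{proof}

\end{document}
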